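\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\title{On a conjecture of Erd\H{o}s and Simonovits: A counterexample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\nib}[1]{\medskip\noindent{\bf #1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\z}{\mathrm{z}}
\newcommand{\PG}{\mathrm{PG}}
\newcommand{\K}{\mathbb{K}}
\def\qed{\hfill$\Box$\medskip}

\begin{document}
\maketitle

\begin{abstract}
Write $\ex(n,\mc F)$ for the largest size of an $n$-vertex graph containing no member of $\mc F$, and $\z(n,\mc F)$ for the same maximum over bipartite graphs. In 1982, Erd\H{o}s and Simonovits conjectured that every finite family $\mc F$ of bipartite graphs satisfies $\ex(n,\mc F\cup\{C_3,C_5,\dots,C_k\})\sim\z(n,\mc F)$ for some odd $k$. We disprove this with a family of connected graphs, each containing a cycle. Keevash, Sudakov and Verstra\"ete proved the conjecture for $\{C_4,C_6,\dots,C_{2\ell}\}$ when $\ell\in\{2,3,5\}$, and we also settle the case $k=2\ell+1$ left open in their exact theorem. The counterexample rests on a rigidity lemma for nearly extremal $C_4$-free graphs. The same lemma gives a finite family whose Tur\'an number has order $n^{3/2}$ but is not asymptotic to any multiple of $n^{3/2}$.
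\end{abstract}

\section{Introduction}

Call a graph {\em $\mc F$-free} if none of its subgraphs belongs to the family $\mc F$. The largest number of edges in such a graph on $n$ vertices is the {\em Tur\'an number} $\ex(n,\mc F)$. If we consider only bipartite graphs, we obtain the {\em Zarankiewicz number} $\z(n,\mc F)$. These two numbers are within a factor of two of each other, and it is natural to ask how many odd cycles must be forbidden to close the gap. Let $\mc C_k=\{C_3,C_5,\dots,C_k\}$ for odd $k$, and let $\mc C_{2\ell}=\{C_4,C_6,\dots,C_{2\ell}\}$. Erd\H{o}s and Simonovits \cite[Conjecture 3]{ES} conjectured that for every finite family $\mc F$ of bipartite graphs there is an odd $k$ with
\begin{equation}\label{conj}
\ex(n,\mc F\cup\mc C_k)\sim\z(n,\mc F).
\end{equation}

They verified this for $\mc F=\{C_4\}$. Keevash, Sudakov and Verstra\"ete \cite{KSV} proved it for $\mc F=\mc C_{2\ell}$ with $\ell\in\{2,3,5\}$. Allen, Keevash, Sudakov and Verstra\"ete \cite{AKSV} proved it for all {\em smooth} families, those whose $m$ by $n$ Zarankiewicz numbers have the form $cmn^{\alpha-1}+O(n^\beta)$ for $m\le n$, with $c>0$ and $1\le\beta<\alpha<2$. These include $K_{2,t}$ and $K_{3,3}$. Jiang, Longbrake and Ma \cite{JLM} sharpened the error term for smooth families. Under a weaker hypothesis on $\mc F$, they also showed that $\mc F\cup\{C_k\}$-free graphs of minimum degree at least $\delta n^{\alpha-1}$ are bipartite once $k$ and $n$ are large.

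\subsection{Main Results}

Our main theorem shows that the conjecture is false.

\begin{thm}\label{main}
There are a constant $\gamma>0$ and a finite family $\mc F$ of connected bipartite graphs, each containing a cycle, such that $\z(n,\mc F)=\Theta(n^{3/2})$ and, for every odd $k\ge3$,
\[ \limsup_{n\to\infty}\frac{\ex(n,\mc F\cup\mc C_k)}{\z(n,\mc F)}\ge1+\gamma^k. \]
\end{thm}

The stronger form of the conjecture studied in \cite{KSV,AKSV,JLM}, with $\{C_k\}$ in place of $\mc C_k$, therefore fails for this family as well, for every odd $k$.

For even cycles, Keevash, Sudakov and Verstra\"ete also proved an exact result \cite[Theorem 1.2]{KSV}. It covers odd $k>2\ell+2$ and the pair $(\ell,k)=(2,5)$. They showed that it fails for odd $5\le k<2\ell$, and asked about $k=2\ell+1$. We settle the two missing cases, so that the result holds for all odd $k>2\ell$.

\begin{thm}\label{even}
Let $\ell\in\{3,5\}$, let $n$ be sufficiently large, and define $q>0$ by $n=2(1+q+\dots+q^\ell)$. Every $\mc C_{2\ell}\cup\{C_{2\ell+1}\}$-free graph with $n$ vertices and at least $(q+1)n/2$ edges is the incidence graph of a generalized $(\ell+1)$-gon of order $q$.
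\end{thm}

\subsection{Oscillating Tur\'an numbers}

A second conjecture of Erd\H{o}s and Simonovits \cite[Conjecture 2]{ES}, also discussed in \cite{AKSV}, states that for a finite family $\mc F$ the ratio $\ex(n,\mc F)/n^\alpha$ tends to a positive limit for some $\alpha$. Our main tool gives a short disproof.

\begin{thm}\label{osc}
There is a finite family $\mc F_0$ with $\ex(n,\mc F_0)=\Theta(n^{3/2})$ such that $\ex(n,\mc F_0)/n^{3/2}$ does not converge.
\end{thm}

The tool says that a nearly extremal $C_4$-free bipartite graph lies in $\PG(2,q)$, with $q$ a power of two, provided that its small subgraphs can be drawn in characteristic two. Its proof is a robust version of the classical coordinatization of a plane by cross-ratios. Embeddings into projective planes also underlie the stability results of He, Ma and Yang \cite{HMY}, which concern graphs much closer to extremal. Forbidden subgraphs sensitive to the characteristic of a finite geometry were used, in a different way, in the recent counterexample to the compactness conjecture of Erd\H{o}s and Simonovits \cite{OAI}.

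\subsection{Organization}

Section 2 gives the construction and outlines the matching bound for bipartite graphs. Section 3 proves the rigidity lemma and Theorem \ref{osc}. Section 4 describes nearly extremal $\mc F$-free graphs. Theorems \ref{main} and \ref{even} are proved in Sections 5 and 6, and Section 7 contains some remarks and open problems.

\subsection{Notation}

We write $e(G)$ for the number of edges of $G$, and $e(X,Y)$ for the number of edges between disjoint sets $X$ and $Y$. An edge {\em meets} a set if it has an end in that set. The points and lines of a projective plane are its {\em elements}. We write $x\sim y$ for incident elements and call such a pair a {\em flag}. An injective map between sets of elements is {\em faithful} if it preserves incidence and non-incidence, and either preserves or interchanges points and lines.

\section{The construction}

\subsection{The forbidden family}

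Fix a large integer $j$, and put $s=10^4j$ and $t=6j$. For $q$ a power of two, the {\em cluster} of order $q$ is the following bipartite graph. For each element $x$ of $\PG(2,q)$ it has $s$ {\em cores} $x_1,\dots,x_s$, one {\em heavy port} and one {\em light port}. We say that these vertices {\em sit at} $x$. Whenever $x\sim y$, we join every core at $x$ to every core at $y$. We also join the heavy port at $x$ to $y_1,\dots,y_r$ and the light port at $x$ to $y_{r+1},\dots,y_{5j}$, where $r=4j$ if $x$ is a line and $r=3j$ if $x$ is a point. Thus each flag carries $s^2+10j$ edges. The {\em thickness} of a port, meaning its number of neighbors at each incident element, is as follows.
\[ \begin{array}{c|cc} &\text{heavy}&\text{light}\\ \hline \text{line}&4j&j\\ \text{point}&3j&2j\end{array} \]

A {\em model} is obtained from a disjoint union of clusters, of any orders, by identifying some disjoint pairs of ports. Each pair must consist of a heavy port and a light port that either sit at the same element or lie in different clusters. A vertex of a model that is not a core is a {\em port vertex}. It contains one or two ports and sits at their elements. Every model has the following properties.
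\begin{itemize}
\item[(M1)] No two port vertices are adjacent. A vertex sits at no more than one element of each cluster. Every neighbor of a core at $x$ sits at an element $y\sim x$ of the same cluster.
\item[(M2)] At each element there sit $s$ cores and at most two port vertices.
\item[(M3)] Suppose $u$ and $v$ sit at no common element. Then their common core neighbors in any one cluster all sit at one element. In particular, if $u$ is a port vertex, they have at most $4j+2j=t$ common neighbors.
\end{itemize}

Let $L$ be large in terms of $j$. Define {\em $\mc F$ to be the family of connected bipartite graphs on at most $L$ vertices that are not subgraphs of any model}. Subgraphs of models are $\mc F$-free, so $\z(n,\mc F)=\Omega(n^{3/2})$. Every tree embeds in a large cluster, so each member of $\mc F$ contains a cycle.

\subsection{A ring of clusters}

Fix a power of two $\rho\ge s^2$ and an integer $J\ge2$. For a large power of two $q$, put $q_h=q/\rho^{h-1}$ and $N_h=q_h^2+q_h+1$, and set
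\begin{equation}\label{nE}
n=2(s+1)\sum_{h=1}^JN_h-N_J,\qquad E=(s^2+10j)\sum_{h=1}^Jq_h^3.
\end{equation}

\begin{prop}\label{lower}
$\ex(n,\mc F\cup\mc C_{2J-1})\ge E-4jq_J^3$.
\end{prop}

\nib{Proof.}
Take clusters $\Gamma_1,\dots,\Gamma_J$ of orders $q_1,\dots,q_J$. In $\Gamma_J$, delete the light ports at lines and the heavy ports at points. In each other cluster, choose $N_J$ lines, and identify the two ports at every element other than these. Each cluster now has $N_J$ unpaired heavy ports, all in one of its parts, and $N_J$ unpaired light ports, all in one of its parts. Identify the unpaired heavy ports of $\Gamma_h$ with the unpaired light ports of $\Gamma_{h+1}$, with indices modulo $J$. Call the resulting set of vertices $S_h$.

We obtain a subgraph of a model with $n$ vertices and at least $E-4jq_J^3$ edges. Deleting any one $S_h$ leaves a chain of bipartite graphs, glued along subsets of their parts, and such a chain is bipartite. So an odd cycle meets all $J$ sets $S_h$. Their union is independent, so the cycle has length at least $2J$. \qed

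Theorem \ref{main} will follow from the next bound.

\begin{prop}\label{upper}
If $q$ is sufficiently large then $\z(n,\mc F)<E-4.01jq_J^3$.
\end{prop}

\subsection{Sketch of the upper bound}

\nib{1. Finding a cluster.} A nearly extremal $\mc F$-free bipartite graph resembles the blow-up of a projective plane. The rigidity lemma shows that this plane has order exactly $q_1$.

\nib{2. Iteration.} Spare vertices cannot enlarge the cluster, because the next available order is $2q_1$. Their best use is to form a cluster of order $q_2$, and so on. We account for the edges of each cluster with error $o(q^3)$.

\nib{3. Parity.} Only $N_J$ vertices remain for the ports of the last cluster. The ring gives each of them total thickness $4j+2j$, by combining ports from opposite sides of that cluster. In a bipartite graph we show that the average is at most $35j/6$, even if ports are exchanged with the larger clusters.

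\section{Rigidity of nearly extremal graphs}

\subsection{Bounding the minimum degree}

\begin{lem}\label{clean}
For every $\eps>0$ there is $\eps'>0$ such that the following holds for all large real $Q$. Suppose a $C_4$-free bipartite graph has at most $(1+\eps')Q^2$ vertices in each part and at least $(1-\eps')Q^3$ edges. Then we can delete at most $\eps Q^2$ vertices to leave a nonempty graph of minimum degree at least $(1-\eps)Q$.
\end{lem}

\nib{Proof.}
We may assume $\eps$ is small. In each part $\sum d(v)(d(v)-1)\le(1+\eps')^2Q^4$, and so $\sum(d(v)-Q)^2=O(\eps'Q^4)$. For small $\eps'$, at most $\eps^3Q^2$ vertices have degree below $(1-\eps/2)Q$. Delete these, and then repeatedly delete any vertex with at least $\eps Q/2$ deleted neighbors. If the second phase lasted for $\lceil\eps^3Q^2\rceil$ steps, we would have at most $3\eps^3Q^2$ vertices spanning at least $\eps^4Q^3/2$ edges. But a $C_4$-free graph of this order has $O(\eps^{9/2}Q^3)$ edges. So the process stops sooner, and the remaining graph is as required. \qed

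\subsection{Embedding in a plane}

Let $H$ be a bipartite graph, and call the vertices of its two parts {\em points} and {\em lines}. A {\em drawing} of $S\subseteq V(H)$ is an injection of $S$ into $\PG(2,K)$, for some finite field $K$ of characteristic two, that takes points to points, lines to lines and edges of $H[S]$ to flags.

\begin{lem}\label{rigid}
There are absolute constants $\eps_0>0$ and $L_0$ such that the following holds for all large real $Q$. Suppose $H$ has minimum degree at least $(1-\eps_0)Q$, its parts have size at most $(1+\eps_0)Q^2$, and every connected set of at most $L_0$ vertices has a drawing. Then $H$ can be identified with a subgraph of the incidence graph of $\Pi=\PG(2,q)$, where $q$ is a power of two and $|q-Q|\le Q/10$.

Moreover, for every set $T$ of elements of $\Pi$ there is a connected set $S\supseteq T\cap V(H)$ in $H$, of size bounded in terms of $|T|$, such that every drawing of $S$ agrees on $T\cap V(H)$ with a faithful map of $T$ into the same plane.
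\end{lem}

\nib{Proof.}
Write $\eps=\eps_0$. All implied constants in this proof are absolute. The graph $H$ is $C_4$-free, and we write $u\vee v$ for the common neighbor of distinct vertices $u,v$ when it exists. A vertex $v$ has a common neighbor with at least $d(v)((1-\eps)Q-1)$ others. Hence all degrees are $(1+O(\eps))Q$, both parts have size $(1+O(\eps))Q^2$, and
\begin{equation}\label{miss}
\text{for each $v$, only $O(\eps)Q^2$ vertices $u$ in its part have no $u\vee v$.}
\end{equation}
In particular $H$ has diameter at most five.

Call a statement {\em certified} if it holds in every drawing of some set of $O(1)$ vertices. We will only combine $O(1)$ certified statements at a time. For large $L_0$ they then hold together in some drawing, since their sets lie in a connected set of $O(1)$ vertices.

\nib{1. Moving quadruples.}
A {\em quadruple} is a sequence of four distinct vertices with a common neighbor. In a drawing that includes this neighbor, it has a cross-ratio in $K\setminus\{0,1\}$. We normalize so that $[\infty,0,1,\lambda]=\lambda$. A {\em move} replaces a quadruple $(u_i)$ by a quadruple $(u_i')$ with $u_i'$ adjacent to $u_i$ for each $i$. In a drawing, the common point of the four lines cannot lie on the common line of the four points, or three of the lines would coincide. So a move is a perspectivity, and it preserves the cross-ratio.

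We claim that {\em for every quadruple $R$, all but $O(\eps)Q^5$ of the $(1+O(\eps))Q^5$ collinear triples $(a,b,c)$ extend to a quadruple $(a,b,c,d)$ that can be reached from $R$ in at most five moves}.

By (\ref{miss}), one move takes four concurrent lines to four collinear points. So suppose $R=(p_1,p_2,p_3,p_4)$ lies on a line $\ell_0$. Choose a point $a$, a line $\ell$ through $a$, and a line $m$. There are $(1+O(\eps))Q^5$ choices. Discard the $O(Q^4)$ choices in which $a$ lies on $\ell_0$ or $m$, or $m$ contains some $p_i$, or $\ell$ contains $p_1$. Now try to form
\[ r_i=a\vee p_i,\qquad x_i=r_i\vee m,\qquad r_i'=p_1\vee x_i,\qquad y_i=r_i'\vee\ell\qquad(1\le i\le4). \]
If these all exist then, because of the choices discarded, each of the four sequences has distinct entries. So $(y_i)$ is reached from $R$ in four moves.

Each step fails for only $O(\eps)Q^5$ choices. For $r_i$ and $x_i$ this follows from (\ref{miss}), applied to $a$ and to $m$. For $i=1$ we then have $r_1'=r_1$ and $y_1=a$, so let $i>1$. If $r_i'$ does not exist, there are $O(\eps)Q^2$ options for $x_i$. Each determines $r_i$ and leaves $O(Q)$ options for each of $a$, $\ell$ and $m$. If $y_i$ does not exist, there are $O(Q)$ options for $r_i'$, then $O(\eps)Q^2$ for $\ell$, and then $O(Q)$ for $a$. These determine $x_i=r_i\vee r_i'$ and leave $O(Q)$ options for $m$.

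Finally, the triple $(y_1,y_2,y_3)$ determines $a$ and $\ell$, then $x_2$ and $x_3$, and hence $m$. So different choices give different triples, which proves the claim.

\nib{2. The field.}
Given two quadruples, apply the claim to both with the same triple $(a,b,c)$. If they give the same $d$, their cross-ratios are certified to be equal. Otherwise they are certified to be different. This divides the quadruples into equivalence classes. Let $\K$ be the set of classes together with two symbols $0$ and $1$. The {\em value} of a class in a drawing is the cross-ratio of a fixed representative, and $0$ and $1$ have their usual values.

Let $\lambda$ and $\mu$ be classes. Permuting a quadruple gives classes with certified values $1/\lambda$ and $1-\lambda$. The map $(a,b,c)\mapsto(a,b,d)$ given by the claim for $\lambda$ is injective, as we see in any drawing. So we can choose the triple such that $(a,b,c,d)$ is in $\lambda$ and some $(a,b,d,e)$ is in $\mu$. Then either $e=c$ and the product of the values is $1$, or this product is $[a,b,c,e]$. Sums are obtained from $\lambda+\mu=\lambda(1-\mu/\lambda)$.

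Thus $\K$ has an addition and a multiplication that are certified to agree with those of the values. Distinct members of $\K$ have distinct values, so any instance of a field axiom can be checked in a single drawing. Hence $\K$ is a field of characteristic two.

A fixed collinear triple extends to at least $(1-\eps)Q-3$ inequivalent quadruples. On the other hand, each class contains at least $(1-O(\eps))Q^5$ of the $(1+O(\eps))Q^6$ collinear quadruples. So $q=|\K|$ is $(1+O(\eps))Q$.

\nib{3. Coordinates.}
Fix points $e_1,e_2$ on a line $\ell$, further lines $\ell_1,\ell_1'$ through $e_1$, and further lines $\ell_2,\ell_2'$ through $e_2$. In each drawing use the coordinates in which $\ell$ is at infinity and these four lines are $X=0$, $X=1$, $Y=0$ and $Y=1$. Say that a vertex {\em has coordinates} if there is a vector in $\K^3$ whose value is certified to be a homogeneous coordinate vector for it.

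Suppose $e_1\vee p$ and $e_2\vee p$ exist and differ from $\ell$. The $X$-coordinate of $p$ is $0$, $1$ or $[\ell,\ell_1,\ell_1',e_1\vee p]$, and similarly for $Y$. So $p$ has coordinates, and by (\ref{miss}) this covers all but $O(\eps)Q^2$ points. Fewer than $Q/2$ lines contain at most one of these points, since $\lceil Q/2\rceil$ such lines would cover more than $Q^2/4$ other points. If two neighbors of a vertex have coordinates then so does the vertex, by taking a cross product. Three rounds of this give coordinates to all but $Q/2$ lines, then to all points, and then to all lines.

Proportionality and orthogonality of vectors in $\K^3$ are decided by $O(1)$ field operations and comparisons, each of which is certified. Checking in drawings, we see that the coordinates embed $H$ in $\PG(2,\K)$. For the last assertion, fix a vector for each element of $T$ and map the element to the value of its vector. This map is faithful once $S$ contains the sets needed for all the computations involved. \qed

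\subsection{Proof of Theorem \ref{osc}}

We use the following stability theorem \cite[Theorem 1.1]{KSV}. Its hypothesis that the average degree is $O(n^{1/\ell})$ is automatic by \cite{BS}.

\begin{thm}[Keevash, Sudakov and Verstra\"ete]\label{stab}
Let $\ell\in\{2,3,5\}$ and let $k>2\ell$ be odd. An $n$-vertex $\mc C_{2\ell}\cup\{C_k\}$-free graph of average degree $d\ge(1-o(1))(n/2)^{1/\ell}$ has $d\sim(n/2)^{1/\ell}$, and can be made bipartite by deleting $o(dn)$ edges.
\end{thm}

Let $\mc F_0$ consist of $C_5$ and all connected bipartite graphs on at most $L_0$ vertices that are not subgraphs of the incidence graph of any $\PG(2,2^r)$. Then $C_4\in\mc F_0$. These incidence graphs and Theorem \ref{stab} show that $\ex(n,\mc F_0)/(n/2)^{3/2}$ is bounded away from zero and has upper limit $1$.

Suppose the ratio tends to $1$, and take $n=2Q^2$ with $Q=2^{r+1/2}$. By Theorem \ref{stab} there is a bipartite $\mc F_0$-free graph with $(1-o(1))Q^3$ edges. A $C_4$-free graph with parts of sizes $a$ and $b$ has at most $(ab)^{3/4}+a+b$ edges \cite[Proposition 3.10]{KSV}, so both parts have size $(1+o(1))Q^2$. Lemmas \ref{clean} and \ref{rigid} now give a power of two within $Q/10$ of $Q$, which is impossible. \qed

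\section{The structure of $\mc F$-free graphs}

Throughout Sections 4 and 5, $G$ is an $\mc F$-free bipartite graph with a fixed bipartition. The implied constants in $O(\cdot)$ may depend on $j$ and $J$. The letter $\eta$ stands for a positive quantity that depends only on $j$ and tends to zero as $j\to\infty$. It may change from one occurrence to the next.

A {\em chart} on $W\subseteq V(G)$ is an embedding of $G[W]$ as a subgraph of a model. A disjoint union of models is a model, so every set of at most $L$ vertices has a chart. A statement is {\em forced} if it holds in every chart on some {\em witness} set whose size is bounded in terms of $j$ alone. It then holds in every chart on a larger set. Each deduction below combines a number of forced statements that is bounded in terms of $j$. We choose $L$ to exceed the total size of their witnesses, so that they hold together in some chart. In particular, {\em $L$ does not depend on $J$}.

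\subsection{Counting edges}

Let $G'$ be an induced subgraph of $G$ with $\nu$ vertices. In this section all neighborhoods are taken in $G'$. Call a vertex {\em marked} if there are at least $3s$ other vertices with each of which it has more than $t$ common neighbors. By (M2) and (M3), a marked vertex is forced to be a core. Let $X$ and $Y$ be the sets of marked vertices in the two parts, and let $U$ be the set of unmarked vertices.

Relate two marked vertices if they have more than $s$ marked common neighbors, and call the connected components of this relation {\em classes}. By (M3), related vertices are forced to sit at the same element. So the class of any marked vertex $v$ has size $\sigma(v)\le s$, and its members are forced to sit at one element.

\begin{lem}\label{count}
\begin{itemize}
\item[(i)] At most $|U|\sqrt{t\nu}+O(\nu)$ edges of $G'$ meet $U$.
\item[(ii)] For $Y'\subseteq Y$ we have $e(X,Y')\le|X|\big(\sum_{v\in Y'}\sigma(v)\big)^{1/2}+O(\nu)$, and similarly with the parts interchanged. Hence $e(X,Y)\le\sqrt s\,(|X||Y|)^{3/4}+O(\nu)$.
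\end{itemize}
\end{lem}

\nib{Proof.}
(i) Let $e=\sum_{u\in U}d(u)$. By the Cauchy--Schwarz inequality,
\[ e^2/\nu\le\sum_{u,u'\in U}|N(u)\cap N(u')|\le t|U|^2+3se. \]

(ii) Let $e=e(X,Y')$, and work in the graph between $X$ and $Y'$. Fix an edge $ab$. In any chart, a $4$-cycle $abcd$ of cores has $c$ sitting with $a$ or $d$ sitting with $b$. So there are at most $2s-2$ such cycles with all $c$ distinct and all $d$ distinct. Take a maximal collection of them. Every $4$-cycle through $ab$ shares $c$ or $d$ with one in this collection.

Call a $4$-cycle {\em proper} if its vertices lie in four different classes. In a proper cycle, fixing $c$ leaves at most $s$ choices for $d$, and vice versa. So $ab$ lies in at most $4s^2$ proper cycles, and there are $O(e)$ proper cycles in all. Now consider
\[ \sum_{v\in Y'}\frac{|N(v)\cap X|^2}{\sigma(v)}=\sum_{a,c\in X}\ \sum_{v\in N(a)\cap N(c)\cap Y'}\frac1{\sigma(v)}. \]
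Pairs $a,c$ in the same class contribute at most $se$ in total. The $O(e)$ pairs lying in proper cycles contribute at most $s$ each. Every other pair has all its common neighbors in one class, and contributes at most $1$. So the sum is at most $|X|^2+O(e)$, and Cauchy--Schwarz gives $e^2\le(|X|^2+O(e))\sum_{v\in Y'}\sigma(v)$. This proves the first bound. The last bound is the geometric mean of the bounds for the two parts. \qed

Write $\Phi(w)=\sqrt s\,(w/2)^{3/2}$.

\begin{lem}\label{basic}
If $w\ge|X|+|Y|+|U|/2$ then
\[ e(G')\le\Phi(w)+O(w)\qquad\text{and}\qquad e(X,Y)\ge2e(G')-\Phi(w)-O(w). \]
\end{lem}

\nib{Proof.}
Let $f=|U|\sqrt{2tw}$. Since $\nu\le2w$, Lemma \ref{count}(i) gives $e(G')\le e(X,Y)+f+O(w)$. Since $s\ge256t$, Lemma \ref{count}(ii) gives
\[ e(X,Y)\le\Phi(w)\big(1-|U|/(2w)\big)+O(w)\le\Phi(w)-2f+O(w). \]
Both statements follow. \qed

In particular, $\z(n,\mc F)=O(n^{3/2})$.

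\subsection{Finding a cluster}

In this subsection $q$ is any large power of two. We suppose that
\begin{equation}\label{hyp}
\nu=O(q^2),\qquad|X|+|Y|\le(2s+4)q^2,\qquad e(X,Y)\ge(s^2-5s)q^3.
\end{equation}

\begin{lem}\label{locate}
We can give some vertices of $G'$, called {\em located}, a {\em position} in $\Pi=\PG(2,q)$, using points for one part of $G$ and lines for the other, and choose sets $B\subseteq Z$ of located vertices, so that the following hold.
\begin{itemize}
\item[(i)] Take boundedly many located vertices and a bounded set $T$ of elements containing their positions. It is forced that $T$ has a faithful map into the plane of one cluster, under which each of these vertices sits at the image of its position.
\item[(ii)] The vertices of $Z$ are forced to be cores, and an unlocated vertex has at most $s$ neighbors in $Z$.
\item[(iii)] $B$ has at least $(1-\eta)sq^2$ vertices in each part and spans at least $(1-\eta)s^2q^3$ edges.
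\item[(iv)] A vertex outside $Z$ has at most $t(q+1)$ neighbors in $B$.
\end{itemize}
\end{lem}

\nib{Proof.}
By (\ref{hyp}) and Lemma \ref{count}(ii), both $|X|$ and $|Y|$ are $(1\pm\eta)sq^2$, and the average of $\sigma$ on each is at least $(1-\eta)s$. So all but an $\eta$ proportion of the marked vertices lie in {\em large} classes, of size at least $(1-\eta)s>s/2$. By Lemma \ref{count}(ii), the other marked vertices meet at most $\eta s^2q^3$ of the edges between $X$ and $Y$.

Keep only the large classes, and contract each to a vertex. The resulting simple graph has at most $(1+\eta)q^2$ vertices in each part and at least $(1-\eta)q^3$ edges. By (M2), distinct large classes are forced to sit at distinct elements. So a chart on suitable witnesses gives a drawing of any bounded connected set of large classes, after applying a duality if necessary. In particular, the contracted graph is $C_4$-free.

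By Lemma \ref{clean}, deleting at most $\eta q^2$ classes leaves a graph $H$ to which Lemma \ref{rigid} applies with $Q=q$. This embeds $H$ in $\PG(2,q)$. Let $B$ be the union of the classes in $H$, and give each vertex of $B$ the position of its class. Then (iii) holds, by one more use of Lemma \ref{count}(ii).

We locate further vertices in two rounds. First, for each vertex outside $B$ with neighbors in $B$ at two different positions, choose two such positions and assign it the element incident with both. Let $Z$ consist of $B$ and those newly located vertices that have more than $t$ neighbors in $B$ at a single position. A port vertex has at most $5j$ neighbors at one element, so the vertices of $Z$ are forced to be cores. Second, locate in the same way every remaining vertex with neighbors in $Z$ at two different positions.

To prove (i), add to $T$ the positions used in locating the given vertices, apply the last part of Lemma \ref{rigid}, and use (M1) once for each round. By (i) and (M2), at most $s$ vertices of $Z$ share a position, which completes (ii). By (i) and (M1), an edge from $Z$ to a located vertex joins incident positions. So a vertex outside $Z$ that was located in the first round has at most $t(q+1)$ neighbors in $B$. Any other vertex outside $Z$ has at most $s$. This proves (iv). \qed

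\subsection{The edges of a cluster}

For $x\in\Pi$, let $s-a(x)$ be the number of vertices of $Z$ with position $x$, and put $\alpha=\sum_xa(x)$. Call $x$ {\em full} if $a(x)=0$. The {\em attendants} of a full element $x$ are the vertices outside $Z$ with position $x$. By (M2) there are at most two, and they are forced to be port vertices. Let $\theta(x)\le5j$ be the largest number of edges between the attendants of $x$ and the vertices of $Z$ at any one position. We measure how far we are from a complete cluster by
\[ D=q\Big(\frac{s\alpha}5+\sum_{x\text{ full}}\big(5j-\theta(x)\big)\Big). \]

\begin{lem}\label{deficit}
At most $(s^2+10j)q^3-D+O(q^2)$ edges of $G'$ meet $Z$. Also $D\le\eta s^2q^3$.
\end{lem}

\nib{Proof.}
The second statement follows from the first and Lemma \ref{locate}(iii). Only $O(q^2)$ edges join $Z$ to unlocated vertices. For a flag $xy$, let $s^2+10j-\delta(x,y)$ be the number of edges that meet $Z$ and join the positions $x$ and $y$. A chart shows that $\delta(x,y)\ge0$. It suffices to prove that $\sum\delta(x,y)\ge D-O(q^2)$, where the sum is over all flags.

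Let $s+2-\beta(y)$ be the number of vertices of $B$ with position $y$. Then at most $\beta(y)$ vertices of $Z\setminus B$ have position $y$. The average of $\beta$ over points, and over lines, is at most $\eta s\le t/3$. Call $x$ {\em exceptional} if $\sum_{y\sim x}\beta(y)>tq$. Any function $f$ of mean zero on the points satisfies
\[ \sum_{\text{lines }x}\Big(\sum_{y\sim x}f(y)\Big)^2=q\sum_yf(y)^2. \]
Applying this and its dual to $\beta$ minus its mean, we find that only $O(q)$ elements are exceptional.

Let $x$ be neither full nor exceptional. At most $a(x)+2$ vertices outside $Z$ have position $x$. Each has at most $t(q+1)$ neighbors in $B$ and at most $tq$ in $Z\setminus B$. The vertices of $Z$ at $x$ send at most $s(s-a(x))+5j$ edges to any one position. Therefore
\[ \sum_{y\sim x}\delta(x,y)\ge(q+1)\big(sa(x)-2t(a(x)+2)\big)\ge\tfrac12sq\,a(x). \]
So the flags containing a non-full element contribute at least $sq\alpha/4-O(q^2)$.

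If $x$ and $y$ are both full then $\delta(x,y)\ge(5j-\theta(x))+(5j-\theta(y))$. At most $(q+1)\alpha$ flags contain a non-full element. So the flags with both elements full contribute at least
\[ (q+1)\sum_{x\text{ full}}\big(5j-\theta(x)\big)-5j(q+1)\alpha. \]
Adding the two contributions proves the lemma, as $s/4-6j\ge s/5$. \qed

\section{Proof of Theorem \ref{main}}

We first prove Proposition \ref{upper}. Let $n$ and $E$ be as in (\ref{nE}), and suppose for a contradiction that $G$ has $n$ vertices and at least $E-4.01jq_J^3$ edges. We construct induced subgraphs $G=G_0\supseteq G_1\supseteq\dots\supseteq G_J$. At {\em level} $i$ we apply Lemmas \ref{locate} and \ref{deficit} to $G_{i-1}$, with $q_i$ in place of $q$, and obtain $\Pi_i$, $Z_i$, $\alpha_i$ and $D_i$. We first analyze the levels already constructed. In Section \ref{iterate} we check that (\ref{hyp}) holds at the next level.

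\subsection{Removing a cluster}

Call an element $x\in\Pi_i$ {\em good} if it is full and $\theta(x)>4j$. Let $g_i$ be the number of good elements. A good element gives one {\em heavy token} and one {\em light token} to its attendants, in such a way that each recipient is forced to contain the corresponding port at $x$.

This is possible for the following reason. A sole attendant must contain both ports, since no port has thickness above $4j$. If there are two attendants, they contain one port each. One of them has more than $2j$ neighbors in $Z_i$ at a single position, so it must contain the heavy port, and the other must contain the light port.

Call a vertex {\em closed} once it holds two tokens. Obtain $G_i$ from $G_{i-1}$ by deleting $Z_i$ and the closed vertices.

The sets $Z_h$ are disjoint, so by (M2) full elements from different levels are forced to have different images. Hence no vertex receives two tokens of the same kind, and a closed vertex is forced to consist of the two ports named by its tokens. A vertex holding a token is forced to be a port vertex. So it is unmarked in every $G_h$ containing it, and it belongs to no $Z_h$.

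Put
\[ \Delta_i=\sum_{h\le i}D_h,\qquad m_i=\sum_{h\le i}\frac{D_h}{jq_h}\le\frac{\Delta_i}{jq_i},\qquad w_i=2(s+1)\sum_{h>i}N_h+m_i. \]
We have $|Z_h|=2sN_h-\alpha_h$, and at most $\alpha_h$ elements of $\Pi_h$ are not full. Each full element that is not good adds at least $jq_h$ to $D_h$. Therefore
\begin{equation}\label{used}
|Z_h|+g_h\ge2(s+1)N_h-\frac{D_h}{jq_h}.
\end{equation}
Give a vertex of $G_i$ weight $1/2$ if it holds a token, and weight $1$ otherwise. The total weight is $n-\sum_{h\le i}(|Z_h|+g_h)\le w_i$. So Lemma \ref{basic} applies to $G_i$ with $w=w_i$.

\subsection{Edges at closed vertices}

Closed vertices are pairwise nonadjacent by (M1). So an edge of $G_{h-1}$ that is not in $G_h$ either meets $Z_h$ or joins a vertex closed at level $h$ to a vertex of $G_h$. Call edges of the second kind {\em stray}.

\begin{lem}\label{stray}
Levels $1,\dots,i$ have at most $\Delta_i/100+o(q^3)$ stray edges in total.
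\end{lem}

\nib{Proof.}
Fix $h,h'\le i$, possibly equal. Let $P$ be the set of closed vertices whose heavy token comes from level $h$ and whose light token comes from level $h'$. Distinct vertices of $P$ have distinct positions in $\Pi_h$, and also in $\Pi_{h'}$. They are forced to sit at no common element, so by (M3) they have at most $t$ common neighbors.

Let $u$ be a vertex of $G_{\max(h,h')}$ with two neighbors $v,v'\in P$. For $r\in\{h,h'\}$, let $x_r$ be the element of $\Pi_r$ incident with the positions of $v$ and $v'$. We claim that, for some $r$, the element $x_r$ is not full and is incident with the positions of all neighbors of $u$ in $P$.

Suppose not. For each $r$, take either the $s$ vertices of $Z_r$ at $x_r$, or a neighbor of $u$ in $P$ whose position is not incident with $x_r$. Consider a chart containing these vertices, $u$, $v$, $v'$ and the relevant witnesses. In this chart $u$ is a core in the cluster of one of the two ports of $v$. So by (M1) it sits at the image of $x_r$ for some $r$. This contradicts (M2) in the first case and (M1) in the second, and proves the claim. Assign $u$ to such an element $x_r$.

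Fix $\xi>0$. Vertices with at most $\xi q$ neighbors in $P$ account for at most $\xi qn$ edges. For $x\in\Pi_r$, let $U_x$ be the set of the other vertices assigned to $x$. Let $P_x$ be the set of vertices in $P$ whose position is incident with $x$, so that $|P_x|\le q+1$. Counting paths of length two with both ends in $P_x$ gives $|U_x|=O(\xi^{-2})$. Any $t+1$ vertices of $U_x$ have at most one common neighbor in $P_x$. So all but $O_\xi(1)$ vertices of $P_x$ have at most $t$ neighbors in $U_x$, and
\[ e(U_x,P_x)\le t|P_x|+O_\xi(1). \]

For fixed $x\in\Pi_r$, the sets $P_x$ arising from all pairs $(h,h')$ have total size at most $2(q_r+1)$, since each element gives out at most two tokens. At most $\alpha_r$ elements of $\Pi_r$ are not full. So the number of stray edges is at most
\[ \sum_{r\le i}2t(q_r+1)\alpha_r+O(\xi q^3)+O_\xi(q^2). \]
As $D_r\ge sq_r\alpha_r/5$, the $r$th summand is at most $D_r/100$. Since $\xi$ is arbitrary, the lemma follows. \qed

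Combining Lemmas \ref{deficit} and \ref{stray} with our assumption on $e(G)$, we obtain
\begin{equation}\label{rest}
e(G_i)\ge(s^2+10j)\sum_{h>i}q_h^3-4.01jq_J^3+0.99\Delta_i-o(q^3).
\end{equation}

\subsection{Iteration}\label{iterate}

We show by induction that $m_i\le q_{i+1}^2$ for $0\le i<J$, starting from $m_0=0$. Given this bound, we have $w_i\le(2s+4)q_{i+1}^2$, so $\Phi(w_i)\le(s^2+4s)q_{i+1}^3$. Also (\ref{rest}) gives $e(G_i)\ge s^2q_{i+1}^3$. By Lemma \ref{basic}, the graph $G_i$ satisfies (\ref{hyp}) with $q_{i+1}$ in place of $q$. So level $i+1$ can be constructed.

Now suppose level $i\ge1$ has just been constructed. Since $m_{i-1}\le q_i^2$ and $D_i\le\eta s^2q_i^3$, we have $m_i\le\eta sq_i^2$. Hence
\[ \sqrt s\,m_i^{3/2}\le\eta sq_im_i\le\Delta_i/100 \]
for large $j$. Lemma \ref{basic} then gives
\begin{equation}\label{restup}
e(G_i)\le\sqrt s\,(w_i-m_i)^{3/2}+\Delta_i/100+O(q^2).
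\end{equation}
If $i<J$ then $w_i-m_i\le3sq_{i+1}^2$, so (\ref{rest}) and (\ref{restup}) give $\Delta_i\le6s^2q_{i+1}^3$. Thus $m_i\le6s^2q_{i+1}^2/(j\rho)\le q_{i+1}^2$, which completes the induction. If $i=J$ then $w_i=m_i$, and the same two inequalities give
\begin{equation}\label{small}
\Delta_J\le4.1jq_J^3.
\end{equation}

\subsection{Parity}

We now contradict (\ref{small}) by counting the attendants at level $J$. Call a token {\em old} if it comes from a level below $J$. Each of these attendants holds at most one old token. In one part of $G$, let $p_0$, $p_1$ and $p_2$ count those holding no old token, an old light token and an old heavy token, respectively. Put $b=p_0+\max(p_1,p_2)$.

This part contains equally many old heavy tokens and old light tokens, say $g$ of each. The $g$ holders of old heavy tokens are distinct from the attendants counted by $p_0+p_1$. The $g$ holders of old light tokens are distinct from those counted by $p_0+p_2$. So the part has at least $g+b$ vertices outside all the sets $Z_h$. Let $b_1$ and $b_2$ be the values of $b$ in the two parts. By (\ref{nE}) and (\ref{used}),
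\begin{equation}\label{budget}
b_1+b_2\le n-\sum_{h<J}(|Z_h|+g_h)-|Z_J|\le N_J+m_{J-1}+\alpha_J.
\end{equation}

An attendant of $x\in\Pi_J$ with no old token contributes at most $5j$ to $\theta(x)$. One with an old heavy token is forced to contain only the light port at $x$, so it contributes at most $2j$. One with an old light token is forced to contain only the heavy port at $x$, so it contributes at most $4j$. It can contribute more than $3j$ only if it is forced that the image of $x$ is a line. By Lemma \ref{locate}(i), this cannot happen in both parts of $G$.

So in one part the sum of $\theta(x)$ over the full elements is at most $5jp_0+3jp_1+2jp_2\le5jb$. In the other part it is at most
\[ \min(6jb,\,5jN_J)\le\tfrac56\cdot6jb+\tfrac16\cdot5jN_J=5jb+\tfrac56jN_J. \]
At least $2N_J-\alpha_J$ elements are full, so (\ref{budget}) gives
\[ \frac{D_J}{q_J}\ge\frac{s\alpha_J}5+5j(2N_J-\alpha_J)-5j(N_J+m_{J-1}+\alpha_J)-\tfrac56jN_J\ge\tfrac{25}6jN_J-5jm_{J-1}. \]
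Also $\Delta_{J-1}\ge jq_{J-1}m_{J-1}\ge5jq_Jm_{J-1}$. Hence $\Delta_J\ge\frac{25}6jq_J^3$, contradicting (\ref{small}). This proves Proposition \ref{upper}.

Finally, given an odd $k\ge3$, take $J=(k+1)/2$. Since $E\le2s^2q^3$, Propositions \ref{lower} and \ref{upper} show that for every large power of two $q$ the corresponding $n$ satisfies
\[ \frac{\ex(n,\mc F\cup\mc C_k)}{\z(n,\mc F)}\ge1+\frac{jq_J^3}{200s^2q^3}\ge1+\rho^{-2k}. \]
Neither $\mc F$ nor $\rho$ depends on $k$, so Theorem \ref{main} holds with $\gamma=\rho^{-2}$. \qed

\section{Proof of Theorem \ref{even}}

Write $q(n)$ for the number $q$ in the statement, and put $f(n)=(q(n)+1)n/2$. Besides Theorem \ref{stab}, we use three known results.
\begin{itemize}
\item[(A)] A bipartite $\mc C_{2\ell}$-free graph on $n$ vertices has at most $f(n)$ edges, with equality only for the incidence graph of a generalized $(\ell+1)$-gon of order $q$ \cite[Proposition 3.9]{KSV}.
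\item[(B)] If such a graph has average degree $d\sim(n/2)^{1/\ell}$, then sets $S$ and $T$ in opposite parts satisfy $e(S,T)=2d|S||T|/n+o(n^{1+1/\ell})$ \cite[Theorem 5.1]{KSV}.
\item[(C)] An $n$-vertex graph of minimum degree at least two and average degree $d$ has at least $nd(d-1)^{i-1}$ walks of length $i$ that never use the same edge twice in succession \cite{AHL}.
\end{itemize}

Let $G$ be as in the theorem. By (A) it suffices to show that $G$ is bipartite. As in \cite[Section 4.3]{KSV}, we may assume that its minimum degree exceeds $q/4$. Indeed, delete vertices of degree at most $q/4$ one at a time. The process stops at some order $m>n/2$, since otherwise we reach a graph of average degree at least $(3/2-o(1))q$, contrary to Theorem \ref{stab}. For $i\ge n/2$ we have $f(i)-f(i-1)>q(i)/2>q/4$. So the remaining graph has at least $f(m)$ edges, and more if $m<n$. If it is bipartite then (A) gives $m=n$.

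Let $H$ be a largest spanning bipartite subgraph of $G$, with parts $A$ and $B$. It has minimum degree above $q/8$ and girth above $2\ell$, so its maximum degree is $O(q)$. By Theorem \ref{stab} its average degree $d$ is asymptotic to $q$, and then (B) gives $|A|\sim|B|\sim n/2$. Call the edges of $G$ outside $H$ {\em internal}. The first two steps below follow the treatment of $\{C_4,C_5\}$ in \cite{KSV}. The third replaces the minimum degree estimate used there, which is too weak when $\ell>2$.

\nib{1. Every vertex meets $o(q)$ internal edges.}
Suppose $x\in A$ meets at least $\eps q$ of them, for some fixed $\eps>0$. By a random choice, color the vertices red and blue so that every vertex has at least $q/20$ neighbors in $H$ of each color, and $x$ has at least $\eps q/3$ blue neighbors in $A$.

Consider paths of length $\ell$ from $x$ of two kinds. Those of the first kind lie in $H$ and are red apart from $x$. Those of the second kind start with an internal edge, continue in $H$, and are blue apart from $x$. Two paths of the same kind have different ends, or they would create an even cycle of length at most $2\ell$. So the two kinds reach sets of size $\Omega(n)$, in $B$ and $A$ respectively. By (B) there is an edge between these sets. It completes a $C_{2\ell+1}$, a contradiction.

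\nib{2. Every internal edge has a poor end.}
Here a vertex is {\em poor} if at most $0.3n$ vertices lie at distance exactly $\ell$ from it in $H$. Suppose $xy$ is an internal edge with neither end poor. Then $\Omega(n)$ vertices $w$ are joined to both $x$ and $y$ by paths of length $\ell$ in $H$. As there is no $C_{2\ell+1}$, the two paths meet before $w$, and by the girth they then coincide.

So $w$ is at distance $\ell-i$ from the midpoint of a path of length $2i$ from $x$ to $y$, for some $1\le i<\ell$. Such a path is determined by its first $i-1$ edges, since the rest has length $i+1\le\ell$. This leaves only $O(q^{\ell-1})=o(n)$ choices for $w$, a contradiction.

\nib{3. There are no poor vertices.}
Let $p$ be their number. The walks in (C) of odd length at most $\ell$ in $H$ have distinct ordered pairs of ends, and the ends lie in opposite parts. A poor vertex starts at most $0.3n+o(n)$ of these walks. So there are at most $2|A||B|-pn/10$ of them in all.

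Put $g(x)=1+x+\dots+x^\ell$, so that $g(q)=n/2$. By (C) there are at least $ng(d-1)$ such walks, and so $g(d-1)\le g(q)-p/10$. Since $g$ is convex and $g'(q)\le\ell n/(2q)$, we obtain $q+1-d\ge pq/(5\ell n)$. That is,
\[ e(H)\le f(n)-\frac{pq}{10\ell}. \]
Steps 1 and 2 give $f(n)\le e(G)\le e(H)+p\cdot o(q)$. Hence $p=0$, and $G=H$ is bipartite. \qed

\section{Concluding remarks}

\noindent$\bullet$ If $\z(n,\mc F)=\Theta(n^\alpha)$ with $\alpha>1$, then (\ref{conj}) does hold when $k/\log\log n\to\infty$. To see this, take an $\mc F\cup\mc C_k$-free graph and repeatedly delete vertices of degree below $\eps n^{\alpha-1}$, losing at most $\eps n^\alpha$ edges. Suppose the ball of radius $r$ about a remaining vertex has $\beta_rn$ vertices. Counting the edges that meet it gives $\eps\beta_r=O(\beta_{r+1}^\alpha)$. So balls of radius $O(\log\log n)$ have $\Omega_\eps(n)$ vertices, and each component has diameter $O_\eps(\log\log n)$. A non-bipartite graph of diameter $r$ has an odd cycle of length at most $2r+1$, so the remaining graph is bipartite.

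\medskip\noindent$\bullet$ The excess $\gamma^k$ in Theorem \ref{main} tends to zero with $k$, and we obtain it only along a sparse sequence of $n$. We do not know whether the upper limit in that theorem tends to $1$ as $k\to\infty$ for every finite family.

\medskip\noindent$\bullet$ Our families have many members, and $\mc F_0$ contains $C_5$. We have not decided either conjecture of Erd\H{o}s and Simonovits for a single bipartite graph. Nor have we decided (\ref{conj}) for $\mc C_{2\ell}$ when $\ell\notin\{2,3,5\}$.

\end{document}
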